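# The isomorphism problem is equally hard for all infinite amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ and $A$ be countable amenable groups, with $G$ infinite. We show that isomorphism of arbitrary measure-preserving $A$-actions reduces continuously to isomorphism of free, mixing, zero-entropy $G$-actions. Hence the isomorphism problems of all countably infinite amenable groups are Borel bireducible and complete analytic. This settles the remaining cases of a problem of Kechris. The main step is to prove that the generic mixing action of any countably infinite amenable group has minimal self-joinings.

## 1. Introduction

All groups are countable. All actions preserve the measure on a standard atomless probability space. Let $\mathrm{Act}(G)$ be the Polish space of actions of $G$, with the weak topology.

Kechris [Ke, 18.(IVb)] asked whether isomorphism of free ergodic, or free weakly mixing, actions of an infinite group $G$ is a Borel relation.

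### Previous results

* For $G=\mathbb Z$, Hjorth [Hj] proved that isomorphism of arbitrary transformations is not Borel. Foreman, Rudolph and Weiss [FRW] proved that isomorphism of ergodic transformations is complete analytic. Gerber and Kunde [GK] extended this to mixing zero-entropy transformations, and even diffeomorphisms.
* Gardella and Lupini [GL], following Epstein and Törnquist, answered Kechris's question negatively for every nonamenable group.
* Foreman and Weiss [FW] proved complete analyticity for free ergodic actions of indicable groups, those which map onto $\mathbb Z$.

These results do not cover, for example, $\mathbb Q$, infinite amenable torsion groups, or infinite simple amenable groups.

One can also compare different groups. Chandgotia asks in [B+] how the problem for $\mathbb Z^2$ compares with that for $\mathbb Z$. The survey [Fo] announces a theorem of Weiss on groups $H\times\mathbb Z$. As printed there, it reduces their actions to $\mathbb Z$-actions. The reduction constructed in [FW] goes from $\mathbb Z$ to the larger group, and I know of no published proof in the other direction.

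### New results

**Theorem A.** *Let $G$ and $A$ be amenable, with $G$ infinite. There is a continuous map $a\mapsto S^a$ from $\mathrm{Act}(A)$ to $\mathrm{Act}(G)$ such that:*

1. *every $S^a$ is free, mixing and of zero entropy;*
2. *$S^a\cong S^b$ if and only if $a\cong b$;*
3. *$S^b$ is a factor of $S^a$ if and only if $b$ is a factor of $a$.*

The actions $a,b$ need not be free or ergodic.

**Corollary B.** *Let $G$ be infinite and amenable. Let $\mathcal C\subset\mathrm{Act}(G)$ be any Borel set containing the free mixing zero-entropy actions. Then isomorphism on $\mathcal C$ is Borel bireducible with isomorphism of ergodic transformations, and is complete analytic.*

*Consequently, for every countably infinite group, isomorphism of free ergodic actions and isomorphism of free weakly mixing actions are both non-Borel.*

*Proof.* Apply Theorem A to $(A,G)=(\mathbb Z,G)$, and again with the two groups exchanged. Then use [FRW], and use [GL] for nonamenable groups. ∎

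Theorem A has content even for $A=G=\mathbb Z$: classifying mixing zero-entropy transformations is as hard as classifying all transformations. In particular, Sabok's conjecture in [B+], that conjugacy in $\mathrm{Aut}(X,\mu)$ is a complete orbit equivalence relation, is equivalent to its ergodic version, also asked there. We do not decide that conjecture. Also, by [Fo, Theorem 56], isomorphism of countable graphs reduces to isomorphism on each class $\mathcal C$ above.

The proof needs a $G$-action with as few self-joinings as possible. For an action $T$ on $(X,\mu)$, let $\Delta_g$ be the law of $(x,T_gx)$. For each finite conjugacy class $C\subset G$, the measure
$$\Delta_C=\frac1{|C|}\sum_{g\in C}\Delta_g$$
is a self-joining. We say that $T$ has **minimal self-joinings** (MSJ) if:

* **(J1)** every 2-fold self-joining is a countable convex combination of $\mu\otimes\mu$ and the measures $\Delta_C$;
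* **(J2)** every pairwise independent self-joining, of any finite order, is the product measure.

If all finite conjugacy classes are singletons, this is the usual notion of minimal self-joinings of all orders [Ru, JR]. In general the joinings $\Delta_C$ cannot be avoided.

**Theorem C.** *Let $G$ be infinite and amenable. In the space of mixing $G$-actions with the leash topology, the free actions with MSJ form a comeager set. In particular, they exist.*

Mixing MSJ actions were known for particular groups, including $\mathbb Z$ [Ru], direct sums of finite groups [D1], and, among continuous groups, the Heisenberg group [D2]. Bashtanov proved that generic mixing actions of $\mathbb Z$ and $\mathbb Z^d$ have rank one, and deduced rigidity properties from this [B1, B2]. For general amenable groups, Danilenko [D3] constructed free mixing zero-entropy actions, answering a question of Rudolph. Theorem C strengthens that result (see Lemma 4).

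### Method

We use the key idea of [B1], whose colouring technique comes from Ryzhikov [Ry]. A random colouring of a large Rokhlin castle imitates a Bernoulli process uniformly over all times, which gives density in the leash topology. A related colouring appears in [AW].

We show that one colouring can work *uniformly over all joinings* as well. This removes the need for rank-one constructions. Castles are replaced by overlapping translates of a single Følner set, selected by the minimum rule familiar from min-hashing [Br].

We then encode $A$-actions as skew products over an MSJ action. Ergodic cocycles with values in amenable groups are classical [GS], as is their use to control joinings of skew products [LMN, DL]. We need an extra mixing property, so we construct the cocycle directly.

## 2. Conventions and cited tools

From now on $G$ is infinite and amenable, and $g\to\infty$ means that $g$ leaves every finite set. For probability measures on a finite set, put $\|p-q\|=\max_E|p(E)-q(E)|$.

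We use the following results.

* **Bounded differences** [Mc]. Suppose a function $\Psi$ of independent variables changes by at most $b_i$ when the $i$-th variable changes. Then $\mathbb P(|\Psi-\mathbb E\Psi|\ge r)\le2\exp(-2r^2/\sum b_i^2)$.
* **Hyperfiniteness** [OW1]. Modulo a null set, the orbit relation of a $G$-action is an increasing union of measurable equivalence relations with finite classes.
* **Sinai's factor theorem** [OW2]. A free ergodic $G$-action factors onto every Bernoulli shift of smaller entropy.
* **The Abramov–Rokhlin formula** [WZ]. For a skew product $S_g(x,v)=(T_gx,\Phi_{g,x}v)$,
$$h(S)=h(T)+\sup_\zeta\lim_F\frac1{|F|}\int H\Big(\bigvee_{g\in F}\Phi_{g,x}^{-1}\zeta\Big)\,d\mu(x).$$
Here $\zeta$ runs over finite partitions of the fibre, and $F$ runs along a Følner sequence.

Take $X=\{0,1\}^{\mathbb N}$ with the fair-coin measure $\mu$. Let $\alpha_r:X\to\{0,1\}^r$ be the projection to the first $r$ coordinates. For an action $T$, let $p^{T,r}_g$ be the law of $(\alpha_r(x),\alpha_r(T_gx))$.

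The **leash topology** on the set $\mathrm{Mix}(G)$ of mixing actions is given by the metric
$$\sum_r2^{-r}\sup_{g\in G}\|p_g^{T,r}-p_g^{S,r}\|.$$
It refines the weak topology and is completely metrizable [Ti]. Indeed, add a complete metric for $\mathrm{Act}(G)$. A Cauchy sequence then converges weakly, its correlations converge uniformly in $g$, and so its limit is mixing.

## 3. One colouring for all joinings

### 3.1. Addresses

Let $\Omega=[0,1]^G$, with product Lebesgue measure $m$ and action $(g\omega)(h)=\omega(hg)$. This action is free and mixing.

Let $F$ run along a left Følner sequence, and put $n=|F|$. All limits in this section are along that sequence, so $n\to\infty$. Define the *address*
$$\pi(\omega)=\text{the element }s\in F\text{ that minimizes }\omega(s^{-1}).$$
It is defined almost everywhere and is uniformly distributed on $F$.

The point $c(g,\omega)=\pi(g\omega)^{-1}g$ is where $\omega$ attains its minimum on $F^{-1}g$. We have $c(g,\omega)=c(e,\omega)$ exactly when the minimum over $F^{-1}g\cup F^{-1}$ lies in the intersection. Therefore, for each fixed $g$,
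$$\theta(g):=m\{\pi(g\omega)=g\pi(\omega)\}=\frac{|F\cap gF|}{|F\cup gF|}\longrightarrow1.\tag{1}$$

Call $\omega$ *regular* if $|\{s\in F:\pi(s\omega)=t\}|\le2n^{1/4}$ for every $t\in F$.

**Lemma 1.** *We have*
$$\sup_{h\ne e}m\{\pi(h\omega)=\pi(\omega)\}\to0,\qquad m\{\omega\text{ is not regular}\}\le2n\exp(-n^{1/4}/3).$$

*Proof.* Call a site *low* if its value is at most $n^{-3/4}$. A given set of $n$ sites contains no low site with probability at most $\exp(-n^{1/4})$.

Suppose that $\pi(h\omega)=\pi(\omega)=s$ and that both minima are low. Then the distinct sites $s^{-1}$ and $s^{-1}h$ are low. So the first probability is at most $2\exp(-n^{1/4})+n\cdot n^{-3/2}$.

Outside a set of measure $n\exp(-n^{1/4})$, every set $F^{-1}s$ with $s\in F$ contains a low site. In that case $\pi(s\omega)=t$ forces $t^{-1}s$ to be low. The number of low sites in $t^{-1}F$ is binomial with mean $n^{1/4}$. By Chernoff's bound, it exceeds $2n^{1/4}$ with probability at most $\exp(-n^{1/4}/3)$. Sum over $t\in F$. ∎

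### 3.2. Block factors

A *block factor* is a process with a finite alphabet $\Sigma$ of the form
$$W(g)=\Phi\big((U_{\kappa g})_{\kappa\in K}\big),\qquad g\in G,$$
where $K\subset G$ is finite and the variables $U_c$, $c\in G$, are independent and identically distributed.

Write $p$ for the law of $W(e)$, and $\rho(s_1,\dots,s_k)$ for the law of $(W(s_1),\dots,W(s_k))$. Put $\rho_g=\rho(e,g)$ and $L=K^{-1}K$. Then $\rho(s,t)=\rho_{ts^{-1}}$, and
$$\rho(s_1,\dots,s_k)=p^{\otimes k}\quad\text{if }s_is_j^{-1}\notin L\text{ for all }i\ne j.\tag{2}$$

Suppose that $\Psi$ depends on finitely many symbols $W(t)$, and changes by at most $b_t$ when $W(t)$ changes. Changing $U_c$ changes $\Psi$ by at most $\sum_{\kappa\in K}b_{\kappa^{-1}c}$. Bounded differences and Cauchy–Schwarz give
$$\mathbb P(|\Psi-\mathbb E\Psi|\ge r)\le2\exp\Big(-\frac{2r^2}{|K|^2\sum_tb_t^2}\Big).\tag{3}$$

**Lemma 2.** *Let $T$ be mixing, $r\ge1$ and $\varepsilon>0$. There is a block factor such that $p$ is the law of $\alpha_r$ and $\|\rho_g-p_g^{T,r}\|<\varepsilon$ for all $g$.*

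*Proof.* Take independent $\mu$-distributed points $x_c$, $c\in G$, independent of $\omega$. Set
$$W(g)=\alpha_r\big(T_{\pi(g\omega)}x_{c(g,\omega)}\big).$$
This is a block factor of $U_c=(\omega(c),x_c)$ with $K=F^{-1}$. Conditioning on $\omega$ gives
$$\rho_g=\theta(g)\,p_g^{T,r}+(1-\theta(g))\,p\otimes p.$$
By mixing, $\|p_g^{T,r}-p\otimes p\|<\varepsilon$ outside a finite set of $g$. By (1), we can choose $F$ so that $1-\theta(g)<\varepsilon$ on that finite set. ∎

### 3.3. The colouring

We now fix a block factor and use a new, much larger Følner set $F$.

**Proposition 3.** *Fix a block factor $W$, an integer $k\ge2$ and $\varepsilon>0$. For every $F$ sufficiently far along the Følner sequence, there is $w:G\to\Sigma$ such that $\beta=w\circ\pi$ has the following properties.*

*(i) For every $g\in G$, the law of $(\beta(\omega),\beta(g\omega))$ is within $\varepsilon$ of $\rho_g$.*

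*(ii) Let $\lambda$ be any $k$-fold self-joining of $(\Omega,m)$ whose last $k-1$ coordinates are independent. Then the $\lambda$-law of $(\beta(\omega_1),\dots,\beta(\omega_k))$ is within $\varepsilon$ of*
$$\int\rho\big(\pi(\omega_1),\dots,\pi(\omega_k)\big)\,d\lambda.$$

For $k=2$, part (ii) applies to every self-joining.

*Proof.* We show that a sample $w$ of $W$ has both properties with probability tending to one. The symbols $\mathbb P$ and $\mathbb E$ refer to this sample.

**Part (i).** Fix $E\subset\Sigma^2$ and put
$$\Psi_g=\int1_E\big(W(\pi(\omega)),W(\pi(g\omega))\big)\,dm.$$
Then
$$\mathbb E\Psi_g=\int\rho_{\pi(g\omega)\pi(\omega)^{-1}}(E)\,dm.$$
We claim that $\mathbb E\Psi_g-\rho_g(E)\to0$ uniformly in $g$. For $g$ in the finite set $L$, this follows from (1). For $g\notin L$, we have $\rho_g=p\otimes p$, and
$$m\{\pi(g\omega)\pi(\omega)^{-1}\in L\}\le\sum_{l\in L}\Big(1-\theta(l)+m\{\pi(g\omega)=\pi(l\omega)\}\Big).$$
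The right side tends to zero uniformly in $g\notin L$, by (1) and Lemma 1. The claim now follows from (2).

Changing one symbol $W(t)$, $t\in F$, changes $\Psi_g$ by at most $2/n$. By (3),
$$\mathbb P(|\Psi_g-\mathbb E\Psi_g|\ge\varepsilon/2)\le2\exp\big(-\varepsilon^2n/(8|K|^2)\big).$$
If $g\notin FF^{-1}$, the two addresses are independent, so all such $g$ give the same random variable $\Psi_g$. Thus there are at most $n^2+1$ distinct variables $\Psi_g$. A union bound over these variables and over $E$ proves (i).

**Part (ii).** It suffices to treat one set $E\subset\Sigma^k$. For $\mathbf s=(s_1,\dots,s_k)\in G^k$, put
$$\xi(\mathbf s)=1_E(W(s_1),\dots,W(s_k))-\rho(\mathbf s)(E).$$
Write $\boldsymbol\pi(\boldsymbol\omega)=(\pi(\omega_1),\dots,\pi(\omega_k))$. We must show that $|\int\xi\circ\boldsymbol\pi\,d\lambda|<\varepsilon$ for all the joinings $\lambda$ at once.

*Step 1: local averaging.* Choose $M>0$ with $\exp(-M)<\varepsilon/4$, and set $\eta=\varepsilon/(8M)$. Choose a finite set $Q\subset G$ with $k^2|L|/|Q|\le\eta^2$. These choices do not depend on $F$. Put
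$$D(\mathbf s)=\Big|\frac1{|Q|}\sum_{q\in Q}\xi(q\mathbf s)\Big|\in[0,1].$$
The centred variables $\xi(q\mathbf s)$ and $\xi(q'\mathbf s)$ are independent unless $q'\in Lqs_is_j^{-1}$ for some $i,j$. For each $q$, there are at most $k^2|L|$ such $q'$. A second-moment estimate therefore gives
$$\mathbb ED(\mathbf s)\le\eta\qquad\text{for every }\mathbf s\in G^k.\tag{4}$$

*Step 2: an estimate that does not involve $\lambda$.* For $\omega'=(\omega_2,\dots,\omega_k)$, put
$$\mathbf s(s)=(s,\pi(s\omega_2),\dots,\pi(s\omega_k)),\qquad Z(\omega')=\frac1n\sum_{s\in F}D(\mathbf s(s)).$$
By (4), $\mathbb EZ(\omega')\le\eta$. Changing $W(t)$ changes $Z(\omega')$ by at most
$$b_t=\frac{|\{(s,q,i)\in F\times Q\times\{1,\dots,k\}:q\,\mathbf s(s)_i=t\}|}{n|Q|}.$$
We have $\sum_tb_t=k$. If $\omega_2,\dots,\omega_k$ are regular, then also $b_t\le2kn^{-3/4}$. In that case (3) gives
$$\mathbb P(Z(\omega')>2\eta)\le2\exp\Big(-\frac{\eta^2n^{3/4}}{k^2|K|^2}\Big).$$
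By Lemma 1 and Fubini's theorem, $\mathbb E\,m^{\otimes(k-1)}\{Z>2\eta\}$ decays faster than any power of $n$. By Markov's inequality, with probability tending to one,
$$m^{\otimes(k-1)}\{Z>2\eta\}\le n^{-2}.\tag{5}$$

*Step 3: mass transport.* Fix a sample satisfying (5), and let $\lambda$ be any joining as in (ii). By invariance of $\lambda$,
$$\int\xi\circ\boldsymbol\pi\,d\lambda=\int\frac1{|Q|}\sum_{q\in Q}\xi(\boldsymbol\pi(q\boldsymbol\omega))\,d\lambda.$$
Using (1) in each coordinate, we obtain
$$\Big|\int\xi\circ\boldsymbol\pi\,d\lambda\Big|\le\int D\circ\boldsymbol\pi\,d\lambda+2k\max_{q\in Q}(1-\theta(q)).\tag{6}$$

The minimum of $\omega_1$ on $F^{-1}$ exceeds $M/n$ with probability at most $\exp(-M)$. Hence
$$\int D\circ\boldsymbol\pi\,d\lambda\le\exp(-M)+\sum_{s\in F}\int1_{\{\omega_1(s^{-1})\le M/n\}}\,D(s,\pi(\omega_2),\dots,\pi(\omega_k))\,d\lambda.$$
In the term indexed by $s$, replace $\boldsymbol\omega$ by $s\boldsymbol\omega$. Since $\lambda$ is invariant and $(s\omega_1)(s^{-1})=\omega_1(e)$, the sum equals
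$$n\int1_{\{\omega_1(e)\le M/n\}}\,Z(\omega')\,d\lambda.$$
Under $\lambda$, the law of $\omega'$ is $m^{\otimes(k-1)}$. By (5), the last expression is at most
$$n\big(2\eta M/n+n^{-2}\big)=\varepsilon/4+1/n.$$
Thus (6) is at most $\varepsilon/2+o(1)$, uniformly in $\lambda$. ∎

## 4. Proof of Theorem C

For $r\ge1$ and $\delta>0$, define the following subsets of $\mathrm{Mix}(G)$.

* $\mathcal O_2(r,\delta)$ consists of those $T$ for which the $\alpha_r^{\times2}$-image of every 2-fold self-joining is at distance less than $\delta$ from $\operatorname{conv}\{p_g^{T,r}:g\in G\}$.
* For $k\ge3$, $\mathcal O_k(r,\delta)$ consists of those $T$ for which the $\alpha_r^{\times k}$-image of every $(k-1)$-wise independent $k$-fold self-joining is at distance less than $\delta$ from the product law.

**These sets are open.** The measures on $X^k$ with all marginals $\mu$ form a weak\* compact set. On this set, weak\* convergence implies convergence on every measurable rectangle, since the sides can be approximated by clopen sets.

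Suppose that $T^j\to T$ in the leash topology and that $\lambda_j$ witnesses $T^j\notin\mathcal O_k(r,\delta)$. Pass to a subsequence with $\lambda_j\to\lambda$. Weak convergence of the actions shows that $\lambda$ is a self-joining of $T$. The independence conditions pass to the limit. For $k=2$, the convex hulls converge in Hausdorff distance, because $p_g^{T^j,r}\to p_g^{T,r}$ uniformly in $g$. Hence $\lambda$ witnesses $T\notin\mathcal O_k(r,\delta)$.

**The free actions in each set are dense.** Fix $T\in\mathrm{Mix}(G)$. Since $\mathcal O_k(r',\delta)\subset\mathcal O_k(r,\delta)$ for $r'\ge r$, it suffices to do the following for every $r$: find a free $S\in\mathcal O_k(r,\delta)$ with $\sup_g\|p_g^{S,r}-p_g^{T,r}\|$ arbitrarily small.

Given $\varepsilon>0$, take $W$ from Lemma 2. Take $\beta$ from Proposition 3, with $F$ so large that $k^2|L|/n<\varepsilon$. The law of $\beta$ is within $\varepsilon$ of $p$. Change $\beta$ on a set of measure at most $\varepsilon$ to obtain $\beta'$ with law exactly $p$.

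Choose a measure-space isomorphism $\iota:\Omega\to X$ with $\alpha_r\circ\iota=\beta'$. Let $S$ be the Bernoulli action transported by $\iota$. It is free and mixing, and for all $g$,
$$\|p_g^{S,r}-\rho_g\|\le3\varepsilon,\qquad\|p_g^{S,r}-p_g^{T,r}\|\le4\varepsilon.$$

If $k=2$, Proposition 3(ii) puts the image of every self-joining within $3\varepsilon$ of $\operatorname{conv}\{\rho_g\}$. It is therefore within $6\varepsilon$ of $\operatorname{conv}\{p_g^{S,r}\}$.

If $k\ge3$ and the joining is $(k-1)$-wise independent, the addresses are pairwise independent and uniform on $F$. The condition in (2) then fails with probability at most $k^2|L|/n$. So the image of the joining is within $(k+2)\varepsilon$ of $p^{\otimes k}$.

Taking $\varepsilon$ small proves density.

**Conclusion.** For $g\ne e$,
$$\mu(\operatorname{Fix}T_g)=\inf_r\mu\{\alpha_r(T_gx)=\alpha_r(x)\}$$
is upper semicontinuous in $T$. Thus the free actions form a $G_\delta$ set, and we have just shown that it is dense. By Baire's theorem, a generic $T$ is free and lies in every $\mathcal O_k(r,1/j)$. Fix such a $T$.

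Every $(k-1)$-wise independent $k$-fold self-joining of $T$, with $k\ge3$, is the product measure. Induction on $k$ gives (J2).

Every 2-fold self-joining $\lambda$ lies in the weak\* closed convex hull of $\{\Delta_g:g\in G\}$. By mixing, $\{\Delta_g\}\cup\{\mu\otimes\mu\}$ is a countable compact set. So $\lambda$ is the barycentre of a probability measure on this set:
$$\lambda=t_\infty\,\mu\otimes\mu+\sum_gt_g\Delta_g.\tag{7}$$
Freeness gives $t_g=\lambda(\operatorname{graph}T_g)$. The map $T_h\times T_h$ sends the graph of $T_g$ to that of $T_{hgh^{-1}}$. Hence $t_g$ is constant on conjugacy classes, and it vanishes on infinite ones. This is (J1). ∎

**Lemma 4.** *Let $T$ be free and mixing, and suppose it satisfies (J1). Every nontrivial factor of $T$ is the algebra of $N$-invariant sets for a finite normal subgroup $N$. Moreover, $h(T)=0$.*

In particular, $T$ is prime if $G$ has no nontrivial finite normal subgroup.

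*Proof.* Let $\mathcal F$ be a nontrivial factor. Write the relatively independent joining $\lambda$ over $\mathcal F$ in the form (7). A set $B$ belongs to $\mathcal F$ exactly when $\lambda(B\times B^c)=0$. Hence $t_\infty=0$, and every $g$ with $t_g>0$ belongs to
$$N=\{g:T_gB=B\text{ for all }B\in\mathcal F\}.$$
This subgroup is normal, and it is finite by mixing. Every $N$-invariant set $B$ satisfies $\lambda(B\times B^c)=0$, so it belongs to $\mathcal F$. This proves the first claim.

Two nontrivial factors, given by $N$ and $N'$, both contain the nontrivial algebra of $NN'$-invariant sets. They are therefore not independent. If $h(T)>0$, Sinai's theorem would give a factor that is a product of two nontrivial Bernoulli shifts, a contradiction. ∎

## 5. An ergodic cocycle that disperses coordinates

Let $\mathfrak S$ be the group of finitely supported permutations of $\mathbb N$. Put $\Lambda=A\times\mathfrak S$. This group acts on $\mathbb N$ through its second factor. Write $[N]=\{1,\dots,N\}$.

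**Proposition 5.** *Let $T$ be a free ergodic $G$-action. There is a measurable map $\varphi:G\times X\to\Lambda$ with $\varphi(gh,x)=\varphi(g,T_hx)\varphi(h,x)$ and the following properties.*

**(C1)** *For all sets $B,B'$ of positive measure and all $\ell\in\Lambda$, there is $g\in G$ such that*
$$\mu\{x\in B:T_gx\in B',\ \varphi(g,x)=\ell\}>0.$$

**(C2)** *For every $N$,*
$$\mu\{x:\varphi(g,x)[N]\cap[N]\ne\varnothing\}\to0\qquad(g\to\infty).$$

*Proof.* Write the orbit relation as an increasing union of finite relations $E_j$, with $E_1$ equality. Choose finite sets $\Lambda_n\uparrow\Lambda$.

We construct a subsequence $(R_n)$ of $(E_j)$ and finite-valued maps $u_n:X\to\Lambda$. We start with $R_1=E_1$ and $u_1\equiv e$. At each step $u_{n+1}=u_nv_n$, where $v_n$ is constant on $R_n$-classes. The formula
$$\varphi(g,x)=u_n(T_gx)u_n(x)^{-1}\qquad\text{when }(x,T_gx)\in R_n$$
is then independent of $n$ and defines a cocycle.

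**The inductive step.** Let $\mathcal Q_n$ be the partition generated by $\alpha_n$ and $u_n$. We ignore its null atoms. Let $J$ be the union of the sets $u^{-1}[n]$ over all values $u$ of $u_n$. Choose a finite set $H\subset\Lambda$ such that:

* **(a)** $|H\cap\gamma^{-1}H|\ge0.9|H|$ whenever $\gamma=u^{-1}\ell u$, with $\ell\in\Lambda_n$ and $u$ a value of $u_n$;
* **(b)** for independent uniform $h,h'\in H$, we have $\mathbb P(h^{-1}J\cap h'^{-1}J\ne\varnothing)\le2^{-n}$.

A Følner set of $A$ times $\mathrm{Sym}([M])$ works for large $M$, since the probability in (b) is then at most $|J|^2/M$.

Almost every orbit meets each $Q\in\mathcal Q_n$ in an infinite set. By dominated convergence, we can choose $R_{n+1}$ later than $R_n$ in the sequence $(E_j)$ so that
$$\int_Q\frac{|[x]_{R_n}\cap Q|}{|[x]_{R_{n+1}}\cap Q|}\,d\mu(x)\le\frac{\mu(Q)}{100|H|}\qquad(Q\in\mathcal Q_n).\tag{8}$$

We now give the $R_n$-subclasses of each $R_{n+1}$-class independent uniform labels from $H$. To do this measurably, choose a transversal $Y$ for $R_{n+1}$. The *type* of $y\in Y$ consists of:

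* the finite set $\{s\in G:(y,T_sy)\in R_{n+1}\}$;
* its partition into blocks induced by $R_n$;
* the atom of $\mathcal Q_n$ containing $T_sy$, for each $s$ in this set.

There are countably many types. For a type with $d$ blocks, split the set of points of that type into $|H|^d$ parts of equal measure, one for each labelling of the blocks. Define $v_n$ on the corresponding classes by these labellings. This completes the step.

**Equidistribution of labels.** Fix $Q\in\mathcal Q_n$. For $y\in Y$, put
$$C_y=[y]_{R_{n+1}}\cap Q,\qquad N_y=|C_y|,\qquad N_{y,h}=|C_y\cap\{v_n=h\}|.$$
Let $m_i$ be the sizes of the intersections of $C_y$ with the $R_n$-classes. Conditionally on the type, $N_{y,h}$ has mean $N_y/|H|$ and variance at most $\sum_im_i^2/|H|$. Thus the conditional mean of $\sum_h|N_{y,h}-N_y/|H||$ is at most $(|H|\sum_im_i^2)^{1/2}$.

We have $\int_YN_y\,d\mu=\mu(Q)$. Also, the integral of $\sum_im_i^2/N_y$ over $\{N_y>0\}$ is the left side of (8). Cauchy–Schwarz gives
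$$\int_Y\sum_{h\in H}\Big|N_{y,h}-\frac{N_y}{|H|}\Big|\,d\mu(y)\le0.1\,\mu(Q).\tag{9}$$

**Proof of (C1).** First suppose that (C1) fails for some $\ell$ and some $B=B'$. Take $n$ with $\ell\in\Lambda_n$. Take an atom $Q\in\mathcal Q_n$, on which $u_n=u$, and put $\gamma=u^{-1}\ell u$.

Inside $C_y$, the cocycle from a point labelled $h$ to a point labelled $\gamma h$ equals $\ell$. So, for almost every $y$ and every $h\in H\cap\gamma^{-1}H$, at least one of these two label sets misses $B$. Each label occurs in at most two pairs $(h,\gamma h)$. By (a),
$$2|C_y\setminus B|\ge\sum_{h\in H\cap\gamma^{-1}H}\min(N_{y,h},N_{y,\gamma h})\ge0.9N_y-2\sum_h\Big|N_{y,h}-\frac{N_y}{|H|}\Big|.$$
Integrating and using (9), we get $\mu(Q\setminus B)\ge0.35\,\mu(Q)$. Thus $\mu(B\mid\alpha_n)\le0.65$ for all large $n$. This contradicts martingale convergence.

For general $B,B'$, ergodicity gives $h\in G$ and a set $B_1\subset B$ of positive measure such that $T_hB_1\subset B'$ and $\varphi(h,\cdot)$ is a constant $\ell'$ on $B_1$. Apply the case just proved to $B_1$ and $\ell'^{-1}\ell$, and compose with $h$.

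**Proof of (C2).** Fix $g$ and $n\ge N$. On the set where $(x,T_gx)\in R_{n+1}\setminus R_n$, the pair $(v_n(x),v_n(T_gx))$ is uniformly distributed on $H^2$. On this set, $\varphi(g,x)[N]\cap[N]\ne\varnothing$ implies
$$v_n(x)^{-1}J\cap v_n(T_gx)^{-1}J\ne\varnothing.$$
By (b), for every $n_0\ge N$ the measure in (C2) is at most
$$\mu\{x:(x,T_gx)\in R_{n_0}\}+\sum_{n\ge n_0}2^{-n}.$$
The first term tends to zero as $g\to\infty$, because the action is free and the $R_{n_0}$-classes are finite. Now let $n_0\to\infty$. ∎

We will also use the following consequence.

**(C3)** *If $\mu(B)>0$, there are infinitely many $g$ with $\mu\{x\in B:T_gx\in B,\ \varphi(g,x)=e\}>0$.*

Indeed, let $P\subset G$ be finite. Choose $B_1\subset B$ of positive measure so small that $B_2=B\setminus\bigcup_{h\in P}T_hB_1$ has positive measure. Applying (C1) to $B_1,B_2$ and $\ell=e$ gives such a $g$ outside $P$.

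## 6. Proof of Theorem A

Fix a free mixing MSJ action $T$, given by Theorem C. Fix a cocycle $\varphi$ over $T$, given by Proposition 5.

Let $(V,\nu)=(X,\mu)^{\mathbb N}$. For $a\in\mathrm{Act}(A)$, define an action $\tilde a$ of $\Lambda$ on $V$ by
$$(\tilde a(\gamma,\sigma)v)_i=a_\gamma v_{\sigma^{-1}i}.$$
Define
$$S^a_g(x,v)=\big(T_gx,\ \tilde a(\varphi(g,x))v\big).$$
A fixed measure-space isomorphism $X\times V\cong X$ lets us regard $S^a$ as an element of $\mathrm{Act}(G)$.

### 6.1. Continuity, freeness, mixing and entropy

For each $\ell\in\Lambda$, the map $a\mapsto\tilde a(\ell)$ is weakly continuous. Dominated convergence shows that $a\mapsto S^a$ is continuous. Each $S^a$ is free because $T$ is free.

Let $f,f'$ be bounded functions on $V$ depending on the coordinates in $[N]$. If $\ell[N]\cap[N]=\varnothing$, then $f$ and $f'\circ\tilde a(\ell)$ are independent. By (C2), as $g\to\infty$,
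$$\int(1_B\otimes f)\,\big((1_{B'}\otimes f')\circ S_g^a\big)=\mu(B\cap T_g^{-1}B')\int f\int f'+o(1).$$
Since $T$ is mixing and these functions span a dense subspace of $L^2$, the action $S^a$ is mixing.

To compute the entropy, fix a set $B$ of measure $\varepsilon>0$. By (C1), for almost every $x$ there is $h$ with $T_hx\in B$ and $\varphi(h,x)=e$. Choose a finite set $P\subset G$ such that one can take $h\in P$ for all $x$ outside a set $B^*$ of measure less than $\varepsilon$.

If $T_gx\notin B^*$, then $\varphi(g,x)=\varphi(hg,x)$ for some $h\in P$ with $T_{hg}x\in B$. Hence
$$\int|\{\varphi(g,x):g\in F\}|\,d\mu(x)\le\varepsilon|F|+\varepsilon|PF|.$$
Since $\varepsilon$ is arbitrary, the left side is $o(|F|)$ along a Følner sequence.

For a finite partition $\zeta$ of $V$, the entropy of $\bigvee_{g\in F}\tilde a(\varphi(g,x))^{-1}\zeta$ is at most $\log|\zeta|$ times the number of distinct cocycle values. The Abramov–Rokhlin formula and Lemma 4 give $h(S^a)=h(T)=0$. This proves part 1.

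### 6.2. All factor maps

**Proposition 6.** *The factor maps from $S^a$ to $S^b$ are exactly the maps*
$$S_z^b\circ(\mathrm{id}_X\times\psi^{\mathbb N}),$$
*where $z$ is central in $G$ and $\psi$ is a factor map from $a$ to $b$.*

*Proof.* These maps are clearly factor maps. Conversely, let
$$\Theta(x,v)=(P_x(v),q_x(v))$$
be a factor map. The law of $(x,P_x(v))$ is a self-joining of $T$. It is ergodic, being a factor of $S^a$. By (J1), it equals $\mu\otimes\mu$ or some $\Delta_C$.

*Step 1: the joining is not the product.* Suppose that it is. Then $P_x$ sends $\nu$ to $\mu$ for almost every $x$.

Choose $f:X\to\{-1,1\}$ with mean zero, and set $f_x=f\circ P_x\in L^2(V)$. By separability, there is a set $B$ of positive measure such that $\|f_x-f_{x'}\|_2\le1$ for all $x,x'\in B$. Thus $\langle f_x,f_{x'}\rangle\ge1/2$ for these points.

Equivariance gives
$$P_{T_gx}\circ\tilde a(\varphi(g,x))=T_g\circ P_x.$$
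When $\varphi(g,x)=e$, it follows that
$$\langle f_{T_gx},f_x\rangle=\int(f\circ T_g)f\,d\mu.$$
By (C3), the right side is at least $1/2$ for infinitely many $g$. This contradicts mixing.

*Step 2: the map on the base is central.* We now have $P_x(v)=T_{c(x,v)}x$, where $c$ is uniformly distributed on a finite conjugacy class $C$. Freeness and equivariance give $c\circ S_g^a=gcg^{-1}$.

The centralizer of $C$ has finite index in $G$, so it is infinite. It leaves $c$ invariant. Since $S^a$ is mixing, $c$ is constant. Thus $C=\{z\}$ with $z$ central. Composing $\Theta$ with $S^b_{z^{-1}}$, we may assume that $P_x(v)=x$.

*Step 3: the fibre map is constant.* Almost every $q_x$ preserves $\nu$, and
$$q_{T_gx}\circ\tilde a(\varphi(g,x))=\tilde b(\varphi(g,x))\circ q_x.\tag{10}$$
Regard $x\mapsto q_x$ as a measurable map into the separable metric space of measurable maps $V\to V$, with convergence in measure.

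Suppose that it is not essentially constant. Then two disjoint balls have preimages $B,B'$ of positive measure. Applying (C1) with $\ell=e$ contradicts (10). So $q_x=q$ almost everywhere.

By (C1), every $\ell\in\Lambda$ occurs as a cocycle value on a set of positive measure. Hence
$$q\circ\tilde a(\ell)=\tilde b(\ell)\circ q\qquad(\ell\in\Lambda).$$

*Step 4: the fibre map acts coordinatewise.* The first coordinate of $q(v)$ is invariant under all finitely supported permutations of $v_2,v_3,\dots$. By the Hewitt–Savage zero–one law, it equals $\psi(v_1)$ for a measurable map $\psi$.

Equivariance under the transposition $(1\ i)$ gives $q(v)_i=\psi(v_i)$. The map $\psi$ preserves $\mu$ because $q$ preserves $\nu$. Finally, equivariance under $A$ gives $\psi\circ a_\gamma=b_\gamma\circ\psi$ for all $\gamma\in A$. ∎

Proposition 6 proves part 3. The map $S_z^b\circ(\mathrm{id}_X\times\psi^{\mathbb N})$ is invertible modulo null sets exactly when $\psi$ is. This proves part 2 and completes the proof of Theorem A. ∎
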